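\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\DD}{\mathbb D}
\newcommand{\BB}{\mathbb B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sH}{\mathcal H}
\newcommand{\sI}{\mathcal I}
\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
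\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}

\title[The wild nonabelian Hodge correspondence]{The wild nonabelian Hodge correspondence is~a~homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a smooth complex projective variety with a simple normal crossings divisor, Mochizuki established a bijection between polystable good filtered Higgs bundles and polystable good filtered flat bundles with vanishing Chern numbers. We prove that it is a homeomorphism. The dimension and the irregular type are arbitrary, strictly polystable objects are included, and the parabolic weights and the residues may vary. We also show that the whole character variety of a smooth quasi-projective variety is homeomorphic to a space of parabolic Higgs bundles, with no condition on the monodromy at infinity.
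\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth connected complex projective variety of dimension $n$, let $D=\bigcup_{j\in J}D_j$ be a simple normal crossings divisor, and set $U=X\setminus D$. We fix a very ample line bundle $L$, a rank $r$, and an \emph{irregular type} $\sI$, that is, a good set of possibly ramified irregular values at each point of $D$. The terminology is recalled in Section~\ref{sec:moc}.

Let $\sH$ be the set of isomorphism classes of harmonic bundles on $U$ of rank $r$ and type $\sI$. For $\lambda\in\{0,1\}$, let $\sM_\lambda$ be the set of isomorphism classes of polystable good filtered $\lambda$-flat bundles of rank $r$ and type $(1+\lambda)\sI$ with vanishing Chern numbers. Thus $\sM_0$ consists of meromorphic Higgs bundles and $\sM_1$ of meromorphic flat bundles, each endowed with lattices $P_a$ indexed by $a\in\R^J$. Mochizuki proved that growth conditions along $D$ define bijections
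\[
P^\lambda:\sH\longrightarrow\sM_\lambda .
\]
The resulting bijection $\sM_0\to\sM_1$ is the \emph{wild nonabelian Hodge correspondence}. The set $\sH$ has a topology of analytic nature.

\begin{definition}\label{def:an}
Fix a point $\tilde x$ of the universal cover $\tilde U$. A harmonic bundle with an orthonormal basis at $\tilde x$ amounts to a representation $\pi_1(U)\to\GL_r(\C)$ and an equivariant pluriharmonic map $h$ from $\tilde U$ to the positive Hermitian matrices with $h(\tilde x)=1$. We topologize such pairs by pointwise convergence of the representations and $C^\infty_{\rm loc}$ convergence of the maps. The quotient by the unitary group gives a metrizable topology on $\sH$.
\end{definition}

On $\sM_\lambda$, convergence means that the lattices converge in algebraic families.

\begin{definition}\label{def:alg}\mbox{}
\begin{itemize}
\item[1)] A \emph{grid} is a set $\Gamma=\prod_{j\in J}\Gamma_j$, where each $\Gamma_j\subset\R$ is a nonempty finite union of cosets of $\Z$. It is \emph{admissible} for a filtered bundle $V$ if no $\Gamma_j$ contains a weight of $V$ along $D_j$.
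\item[2)] A \emph{$\Gamma$-system} over a $\C$-scheme $S$ of finite type is a locally free $\sO_{X\times S}(*D)$-module with a relative $\lambda$-connection and an increasing system $(P_b)_{b\in\Gamma}$ of locally free lattices such that $P_{b+\nu}=P_b(\sum\nu_jD_j)$ for $\nu\in\Z^J$.
\item[3)] A sequence $V_i$ in $\sM_\lambda$ \emph{converges} to $V\in\sM_\lambda$ if the following holds for every grid $\Gamma$ admissible for $V$. Each subsequence has a further subsequence for which there are a $\Gamma$-system over some $S$ and points $s_i\to s$ in $S(\C)$, with fibres isomorphic to $(P_bV_i)_{b\in\Gamma}$ at $s_i$ and to $(P_bV)_{b\in\Gamma}$ at $s$.
\end{itemize}
\end{definition}

When the weights are fixed and a moduli scheme is available, this is convergence in its Euclidean topology (see Section~\ref{sec:git}). Our main result is the following.

\begin{thm}\label{thm:main}\mbox{}
\begin{itemize}
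\item[1)] For $\lambda=0$ and for $\lambda=1$, a sequence $H_i$ converges to $H$ in $\sH$ if and only if $P^\lambda H_i$ converges to $P^\lambda H$. Hence Definition~\ref{def:alg} describes a metrizable topology on $\sM_\lambda$, and the correspondence $\sM_0\to\sM_1$ is a homeomorphism.
\item[2)] The Hitchin map, given by the characteristic polynomial of the Higgs field, is proper on $\sH$. In particular the three spaces are locally compact.
\end{itemize}
\end{thm}

For $D=\varnothing$ this is Simpson's theorem \cite[Th.\,7.18]{Sim94}. For logarithmic poles with nilpotent residues and trivial weights, the homeomorphism is due to Bakker, Brunebarbe and Tsimerman on curves \cite[Th.\,7.13]{BBT24}, and to Tran in any dimension \cite{Tra26}. With irregular singularities, the closest result is that of Biquard and Boalch \cite{BB04}, which concerns stable objects on a curve with unramified type and fixed local data. Section~\ref{sec:earlier} has further references.

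The same method applies to representations of the fundamental group.

\begin{thm}\label{thm:betti}
Let $\sI$ be the tame type, and let $\sM_0^{\rm im}\subset\sM_0$ consist of the Higgs bundles whose residues have purely imaginary eigenvalues. Then the monodromy of the harmonic bundle defines a homeomorphism
\[
\sM_0^{\rm im}\longrightarrow \Hom(\pi_1(U),\GL_r(\C))/\!\!/\GL_r(\C).
\]
\end{thm}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} and Theorem~\ref{thm:betti} in Section~\ref{sec:betti}. Two a priori estimates are deferred to the appendices. Appendix~\ref{app:A} bounds the curvature of a harmonic bundle in terms of the eigenvalues of its Higgs field. This makes the $L^2$ theory of the lattices uniform. Appendix~\ref{app:B} bounds the Higgs field in terms of a single good lattice of the flat bundle. Neither estimate involves stability or the Jordan type of the residues, so both remain valid when these jump.

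\section{Mochizuki's correspondence}\label{sec:moc}

We follow \cite[\S2]{Moc21}. Let $x\in D$, with coordinates centred at $x$ in which $D=(z_1\cdots z_\ell=0)$. A \emph{ramified chart} at $x$ is a map
\[
\rho(u)=(u_1^e,\dots,u_\ell^e,u_{\ell+1},\dots,u_n)
\]
defined on a small polydisc. We still write $D$ for $\rho^{-1}(D)$. We set $\xi_j=u_j\partial_{u_j}$ for $j\le\ell$ and $\xi_j=\partial_{u_j}$ for $j>\ell$.

An irregular type $\sI$ assigns to each $x\in D$ a ramified chart and a finite good set $\sI_x$ of germs of meromorphic functions of $u$ with poles along $D$, taken modulo holomorphic germs. We fix representatives. The only consequence of goodness which we use is that, for $\fa\ne\fb$ in $\sI_x$,
\begin{equation}\label{eq:good}
\fa-\fb=u^{-m}w,\qquad m\in\N^\ell\setminus\{0\},\quad w\text{ holomorphic},\quad w(0)\neq0 .
\end{equation}
The integer $e$ may be replaced with any multiple. The \emph{tame type} is $\sI_x=\{0\}$.

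A \emph{harmonic bundle} is a Higgs bundle $(E,\dbar,\theta)$ with a Hermitian metric $h$ such that $\nabla_h+\theta+\theta^\dagger$ is flat, where $\nabla_h=\partial_h+\dbar$ is the Chern connection. The curvature of $\nabla_h$ is $R(h)=-[\theta,\theta^\dagger]$. The components of $\theta$ commute. Their joint eigenvalues at a point are $r$ covectors, which we call the \emph{eigenforms} of $\theta$.

\begin{definition}\label{def:type}
A Higgs bundle or a harmonic bundle on $U$ is \emph{of type $\sI$} if near each $x\in D$ one has
\[
\rho^*(E,\theta)=\bigoplus_{\fa\in\sI_x}(E_\fa,\,d\fa+\theta_\fa),
\]
where the characteristic polynomial of $\theta_\fa(\xi_j)$ extends holomorphically across $D$ and, for $j\le\ell$, is constant along $u_j=0$. Zero summands are allowed.
\end{definition}

Looking at one smooth point of $D$ on each $D_j$ bounds the poles of the eigenforms by an integer $N$ depending only on $\sI$. So the coefficients of $\det(T-\theta)$ define the continuous \emph{Hitchin map}
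\[
c=(c_1,\dots,c_r):\sH\longrightarrow\BB=\bigoplus_{k=1}^rH^0\bigl(X,\Sym^k(\Omega^1_X(ND))\bigr).
\]

A \emph{filtered bundle} is a locally free $\sO_X(*D)$-module $V$ with lattices $P_aV$, $a\in\R^J$, which locally has a frame $v_1,\dots,v_r$ such that
\begin{equation}\label{eq:frame}
P_aV=\bigoplus_k\sO_X\Bigl(\sum_j\lfloor a_j-a^k_j\rfloor D_j\Bigr)v_k
\end{equation}
for some real numbers $a_j^k$. The elements of $\bigcup_k(a^k_j+\Z)$ are its \emph{weights} along $D_j$. The pull-back by $\rho$ is defined by the frame $\rho^*v_k$ and the numbers $ea_j^k$.

\begin{definition}\label{def:goodfil}
A \emph{good filtered $\lambda$-flat bundle of type $\sI$} is a filtered bundle with an integrable $\lambda$-connection $\DD$ with the following property. For each $x\in D$, the completion of $\rho^*V$ at the origin is a direct sum of $\DD$-invariant filtered bundles $\widehat V_\fa$, $\fa\in\sI_x$, and $\DD-d\fa$ has logarithmic poles on every lattice $P_a\widehat V_\fa$.
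\end{definition}

Stability is slope stability for the parabolic degree with respect to $L$, tested on $\DD$-invariant subsheaves. The \emph{Chern numbers} are the parabolic numbers $c_1(V)L^{n-1}$ and, if $n\geq2$, ${\rm ch}_2(V)L^{n-2}$. After increasing $N$, every object of $\sM_\lambda$ satisfies $\DD(P_aV)\subset P_aV\otimes\Omega^1_X(ND)$.

For a harmonic bundle $H$, let $E^\lambda$ be the holomorphic bundle $(E,\dbar+\lambda\theta^\dagger)$ with the $\lambda$-connection $\lambda\partial_h+\theta$. The Chern curvature of $(E^\lambda,h)$ is $(1+\lambda^2)R(h)$. Let $P_aE^\lambda$ be the sheaf on $X$ of holomorphic sections $s$ of $E^\lambda$ such that $|s|_h=O(\prod|z_j|^{-a_j-\eps})$ for all $\eps>0$. We denote this system of sheaves by $P^\lambda H$.

\begin{thm}[Mochizuki]\label{thm:moc}\mbox{}
\begin{itemize}
\item[1)] $P^\lambda$ is a bijection from $\sH$ to $\sM_\lambda$.
\item[2)] If $(v_k)$ is a frame of $P^\lambda H$ as in \eqref{eq:frame}, then the Gram matrix of the sections $v_k\prod_j|z_j|^{a^k_j}$ and its inverse are $O(\prod|z_j|^{-\eps})$ for all $\eps>0$.
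\end{itemize}
\end{thm}

Part 1) is \cite[Th.\,1.1]{Moc21}, together with the computation of the irregular values in \cite[\S7.4]{Moc11}. Part 2) is the weak norm estimate of \cite[\S21.3]{Moc11}, see also \cite[Th.\,1.4]{FFO26}. We apply it to one harmonic bundle at a time and need no uniformity in it.

By the resolution of turning points of Kedlaya \cite{Ked11} and Mochizuki \cite{Moc11}, every semisimple algebraic flat bundle of rank $r$ on $U$, with its Deligne--Malgrange lattices, is a point of $\sM_1$ for some compactification $X$ and some $\sI$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $\sigma_j$ be the canonical section of $\sO_X(D_j)$, with a metric for which $|\sigma_j|<1/3$. Let $\omega_L>0$ be the curvature form of a metric $h_L$ on $L$. We set
\[
\tau=\prod_j(-\log|\sigma_j|^2),\qquad \psi_b=\prod_j|\sigma_j|^{2b_j},\qquad \omega=M\omega_L-\ddb\log\tau .
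\]
For $M$ large, $\omega$ is the usual complete K\"ahler metric of Poincar\'e type on $U$. It has finite volume and bounded curvature. The theorem follows from four statements.

\begin{proposition}\label{prop:compact}
Let $H_i\in\sH$ be such that $c(H_i)$ converges. Then the curvatures $R(h_i)$ are bounded on $U$ with respect to $\omega$ and $h_i$, uniformly in $i$, and a subsequence of $H_i$ converges in $\sH$.
\end{proposition}

\begin{proposition}\label{prop:lattices}
If $H_i\to H$ in $\sH$, then $P^\lambda H_i\to P^\lambda H$.
\end{proposition}

\begin{lemma}\label{lem:unique}
A sequence in $\sM_\lambda$ has at most one limit.
\end{lemma}

\begin{proposition}\label{prop:bound}
If $P^\lambda H_i$ converges in $\sM_\lambda$, then $c(H_i)$ is bounded.
\end{proposition}

Indeed, Proposition~\ref{prop:compact} gives part 2), and Proposition~\ref{prop:lattices} gives one implication of part 1). Conversely, assume $P^\lambda H_i\to P^\lambda H$. By Propositions~\ref{prop:bound} and~\ref{prop:compact}, every subsequence of $H_i$ has a further subsequence converging to some $H'\in\sH$. Proposition~\ref{prop:lattices} and Lemma~\ref{lem:unique} give $P^\lambda H'=P^\lambda H$, hence $H'=H$. Thus $H_i\to H$.

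\subsection{Compactness}

We first show that the decomposition of Definition~\ref{def:type} is uniform.

\begin{lemma}\label{lem:spectral}
Let $H_i\in\sH$ be such that $c(H_i)$ converges to $c_\infty$.
\begin{itemize}
\item[1)] For each $x\in D$ there is a polydisc $W$ in the ramified chart at $x$ such that, for all $i$, the decomposition of $\rho^*(E_i,\theta_i)$ extends to $W\setminus D$, and the eigenvalues of the $\theta_{i,\fa}(\xi_j)$ are bounded there uniformly in $i$.
\item[2)] Any Higgs bundle on $U$ with characteristic polynomial $c_\infty$ is of type $\sI$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $x$. Splitting the sequence into finitely many parts, we may assume that $r_\fa=\rk E_{i,\fa}$ does not depend on $i$. Let $v$ be a generic linear combination of the $\xi_j$ with constant coefficients. By \eqref{eq:good}, on some polydisc independent of $i$, each $v\fa-v\fb$ with $\fa\neq\fb$ is $u^{-m}$ times a unit. Consider
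\[
Q_{i,\fa}(T)=\det\bigl(T+v\fa-\theta_i(v)\bigr)\Big/\prod_{\fb\ne\fa}(v\fa-v\fb)^{r_\fb}.
\]
Its coefficients are meromorphic on the polydisc, with poles along $D$. The decomposition of $\theta_i$ shows that they are holomorphic near the origin, and that at the origin $Q_{i,\fa}$ is monic of degree $r_\fa$. Every component of $D$ in the polydisc contains the origin, so the coefficients are holomorphic on the whole polydisc. They converge locally uniformly outside $D$, hence everywhere by Cauchy's formula.

By Rouch\'e's theorem there are $R>0$ and a smaller polydisc $W$ such that, for all $i$ and at all points of $W$, exactly $r_\fa$ roots of $Q_{i,\fa}$ lie in $|T|<R$. Shrink $W$ so that the discs of radius $R$ centred at the $v\fa(u)$ are disjoint. They then contain all the eigenvalues of $\theta_i(v)$. The corresponding spectral projectors are holomorphic on the connected set $W\setminus D$, and near the origin they are the projectors onto the $E_{i,\fa}$. So they do not depend on $v$. Letting $v$ run through a basis proves 1).

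The eigenforms depend continuously on the characteristic polynomial. So a Higgs bundle with characteristic polynomial $c_\infty$ splits in the same way on $W\setminus D$. The characteristic polynomials of the $\theta_{i,\fa}(\xi_j)$ are holomorphic and uniformly bounded on $W$, and constant along $u_j=0$ for $j\le\ell$. By Montel's theorem their limits have the same properties. This proves 2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compact}]
On a compact subset of $U$ the eigenforms are bounded. Theorem~\ref{thm:curv}, with the single form $g_1=0$, bounds $R(h_i)$ there.

Let $x\in D$ and let $W$ be as in Lemma~\ref{lem:spectral}. On a smaller polydisc and for $j\le\ell$, the characteristic polynomial of $\theta_{i,\fa}(\xi_j)$ differs from its constant value along $u_j=0$ by $O(u_j)$. So each of its roots is within $O(|u_j|^{1/r})$ of a root $\alpha_j$ of this constant polynomial. The $\alpha_j$ are bounded, and all bounds are uniform in $i$. Consider the forms
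\begin{equation}\label{eq:forms}
d\fa+\sum_{j\le\ell}\alpha_j\,du_j/u_j ,
\end{equation}
of which there are at most $r^\ell\,\#\sI_x$.

Let $y\notin D$ be close to the origin, and set $L_j=-\frac12\log|y_j|$ for $j\le\ell$. Map the unit ball of $\C^n$ to $W\setminus D$ by
\[
u_j=y_j\exp(L_j\zeta_j)\quad(j\le\ell),\qquad u_j=y_j+\eps\zeta_j\quad(j>\ell),
\]
with $\eps$ small and fixed. On this ball $|u_j|\le\exp(-L_j)$ for $j\le \ell$, and at its centre $\omega$ is comparable with the Euclidean metric, uniformly in $y$. Since $L_j|u_j|^{1/r}$ is bounded, each eigenform of the pull-back of $\theta_i$ is at bounded distance from the pull-back of one of the forms \eqref{eq:forms}.

Let $G=d(\fa-\fb)+\sum\beta_jdu_j/u_j$ be the difference of two of them, written in the coordinates $\zeta$. If $\fa=\fb$, then $\nabla G=0$. Otherwise write $\fa-\fb=u^{-m}w$. Let $\Lambda=L_j$ be the largest of the $L_k$ with $m_k>0$. The coefficient of $d\zeta_j$ in $G$ is
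\[
\Lambda u^{-m}(-m_jw+\xi_jw+\beta_ju^m).
\]
So $|G|\ge C^{-1}\Lambda|u^{-m}|$ if $W$ is small. The first and second $\zeta$-derivatives of $w$ are bounded, because the $L_k^2|u_k|$ are. So $|\nabla G|\le C\Lambda^2|u^{-m}|$. As $\Lambda\le|u^{-m}|$, we find $|\nabla G|\le C'|G|^{3/2}$. Theorem~\ref{thm:curv} now bounds $|R(h_i)|_\omega$ at $y$, uniformly in $i$ and $y$. Since $D$ is compact, the first assertion follows.

By \eqref{eq:schur}, the $\theta_i$ are uniformly bounded on compact subsets of $U$. Hence the equivariant maps $h_i$ of Definition~\ref{def:an} are locally uniformly Lipschitz, and the monodromy representations are bounded. By elliptic regularity, a subsequence converges in $C^\infty_{\rm loc}$ to a harmonic bundle. It is of type $\sI$ by Lemma~\ref{lem:spectral}~2).
\end{proof}

\subsection{Convergence of the lattices}

Let $H_i\to H_\infty$ in $\sH$. We write $E_i$ for $E_i^\lambda$, and $(m)$ for the twist by $L^m$. Over any relatively compact open subset of $U$ we identify $E_i$ with $E_\infty$, for $i$ large, by smooth isometries under which the holomorphic structures and the $\lambda$-connections converge. By Proposition~\ref{prop:compact}, the curvatures of the $E_i$, $i\le\infty$, are uniformly bounded with respect to $\omega$.

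Passing to a subsequence, we assume that the weights of $E_i$ along $D_j$, seen as $r$ points of $\R/\Z$, converge. Let $A_j\subset\R$ be the preimage of the set of their limits. We call $b\in\R^J$ \emph{regular} if, for all $j$, the number $b_j$ is neither in $A_j$ nor a weight of $E_\infty$ along $D_j$. For such $b$ there is $\delta=(\delta,\dots,\delta)>0$ such that
\begin{equation}\label{eq:gap}
P_bE_i=P_{b-2\delta}E_i\qquad\text{for $i$ large and for }i=\infty .
\end{equation}

The next lemma transplants sections by $L^2$ estimates, as is done for limits of K\"ahler manifolds in \cite{DS14}.

\begin{lemma}\label{lem:L2}
Let $b$ be regular. There is $m_0$ such that the following holds for all $m\ge m_0$.
\begin{itemize}
\item[1)] $H^q(X,P_bE_i(m))=0$ for $q>0$ and all $i$ satisfying \eqref{eq:gap}.
\item[2)] Every basis of $H^0(X,P_bE_\infty(m))$ is the limit in $C^\infty_{\rm loc}(U)$ of bases of the spaces $H^0(X,P_bE_i(m))$, $i\gg0$.
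\end{itemize}
\end{lemma}

\begin{proof}
Endow $E_i(m)$ with the metric $\tilde h_i=h_ih_L^m\psi_b\tau^\nu$, and let $\|\cdot\|$ be the $L^2$ norm for $\tilde h_i$ and $\omega$. The curvature form of $\tilde h_i$ is that of $(E_i,h_i)$ plus
\[
\nu\omega+(m-\nu M)\omega_L-\ddb\log\psi_b ,
\]
and the last term extends smoothly to $X$. Fix $\nu\ge2$ large, and then $m_0$ large, independently of $i$. For $m\ge m_0$ the curvature of $E_i(m)\otimes K_U^{-1}$ is then at least $\omega$ in the sense of Nakano. Let $U'$ be $U$, or the intersection of $U$ with a coordinate polydisc of $X$. It carries a complete K\"ahler metric. So \cite[Th.\,4.1]{Dem82} gives:
\begin{equation}\label{eq:horm}
\parbox{0.8\textwidth}{every $\dbar$-closed $L^2$ form $g$ of type $(0,q)$, $q>0$, on $U'$ with values in $E_i(m)$ equals $\dbar f$ for some $f$ with $\|f\|\le\|g\|$.}
\end{equation}

The holomorphic sections which are locally $L^2$ on $X$ are those of $P_bE_i(m)$. Indeed, sections of $P_bE_i(m)$ are locally $L^2$ by \eqref{eq:gap}. Conversely, consider the polydisc around a point $z$ with radii $|z_j|/2$ for $j\le\ell$ and fixed radii for $j>\ell$. Once it is rescaled to unit size, $\tilde h_i$ has bounded curvature on it, and $\omega^n$ is comparable with $\tau^{-2}$ times the Lebesgue measure. The mean value inequality gives $|s|^2_{\tilde h_i}\le C\tau^2\|s\|^2$. As $\nu\ge2$, this shows that $s$ is a section of $P_bE_i(m)$.

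Therefore the sheaves on $X$ of $(0,q)$-forms which are locally $L^2$ together with their $\dbar$ form a resolution of $P_bE_i(m)$, by the local case of \eqref{eq:horm}. They are fine, since $\omega$ dominates a multiple of $\omega_L$. The global case of \eqref{eq:horm} gives 1).

Let $s\in H^0(X,P_bE_\infty(m))$. As $\omega$ is complete, there are compactly supported cut-off functions $\chi$ on $U$ which tend to $1$, with $\sup|d\chi|\to0$. Regard $\chi s$ as a section of $E_i(m)$. The norm of its $\dbar$ tends to $\|(\dbar\chi)s\|$ as $i\to\infty$. Correct it by \eqref{eq:horm} and let $\chi$ vary slowly with $i$. This gives sections $s_i\in H^0(X,P_bE_i(m))$ converging to $s$ in $L^2_{\rm loc}$, hence in $C^\infty_{\rm loc}$. So any basis is a limit of linearly independent systems. It remains to prove
\begin{equation}\label{eq:upper}
\limsup_i h^0(X,P_bE_i(m))\le h^0(X,P_bE_\infty(m)).
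\end{equation}

Let $s\in H^0(X,P_bE_i(m))$ with $\|s\|=1$. Write $|s|$ for its norm with respect to $h_ih_L^m$, and set
\[
\varphi=\log\bigl(|s|^2\psi_{b-\delta}\tau^{-\nu}\bigr).
\]
The term $-\nu\log\tau$ contributes $\nu\omega-\nu M\omega_L$ to $\ddb\varphi$, and $\nu\omega$ dominates the curvature of $E_i$. So $\ddb\varphi\ge-C\omega_L$ on $U$, with $C$ independent of $i$ and $s$. By \eqref{eq:gap}, $\varphi$ is bounded above. Hence it extends to a $C\omega_L$-plurisubharmonic function on $X$. For such functions $\varphi-\sup\varphi$ is uniformly bounded in $L^1(X)$. The mean of $\varphi$ over a fixed small ball in $U$ is bounded above, by Jensen's inequality. So $\sup\varphi$ is uniformly bounded above, that is,
\[
|s|^2_{\tilde h_i}\le C'\psi_\delta\tau^{2\nu}.
\]
The right-hand side is integrable and independent of $i$ and $s$. By Montel's theorem and dominated convergence, orthonormal systems of a fixed cardinality in the $H^0(X,P_bE_i(m))$ subconverge to an orthonormal system in $H^0(X,P_bE_\infty(m))$. This proves \eqref{eq:upper}.
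\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lattices}]
Let $b$ be regular. Lemma~\ref{lem:L2}, for $m_0\le m\le m_0+n$, shows that $P_bE_i$ and $P_bE_\infty$ have the same Hilbert polynomial for $i$ large.

Every $a\in A_j$ is a weight of $E_\infty$ along $D_j$. Otherwise, take regular $b,b'$ which differ only in the $j$-th coordinate, with $b_j<a<b'_j$ close to $a$. Then $P_bE_\infty=P_{b'}E_\infty$, while $P_bE_i\subsetneq P_{b'}E_i$ for $i$ large. This contradicts the equality of the Hilbert polynomials. So if $\Gamma$ is a grid admissible for $E_\infty$, all its points are regular.

Let $b$ run through a finite set of representatives of $\Gamma/\Z^J$, and fix $m\ge m_0+n$ for all of them. The sheaves $P_bE_i$ are $m$-regular in the sense of Castelnuovo and Mumford. The bases of Lemma~\ref{lem:L2}~2) thus define points $q_{b,i}$ of one Quot scheme of quotients of $\sO_X(-m)^{d}$, where $d$ depends on $b$. For $k$ large, this scheme is embedded in a Grassmannian by the kernel of
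\[
\C^d\otimes H^0(X,L^k)\longrightarrow H^0(X,P_bE_i(m+k)).
\]
These kernels have constant dimension, and any limit of them lies in the kernel for $i=\infty$. So $q_{b,i}\to q_{b,\infty}$.

Let $S_0$ be the product over $b$ of the open subschemes of locally free quotients. Twisting the universal bundles by the $D_j$ gives a bundle $P_b$ on $X\times S_0$ for every $b\in\Gamma$. To obtain a $\Gamma$-system, one has to add finitely many transition maps between the $P_b$, and a first-order operator on one of them with poles of order at most $N$. These are sections, along the fibres $X\times\{s\}$, of vector bundles on $X\times S_0$. They are parametrized by a linear scheme over $S_0$. We impose that the transition maps commute, that they compose to the inclusions $P_b\subset P_b(D_j)$, and that the operator obeys the Leibniz rule. This defines a closed subscheme $S$, which carries a $\Gamma$-system. The $E_i$ define points $s_i\in S(\C)$.

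Near the point $(q_{b,\infty})_b$, evaluation at finitely many general points of $U$ embeds $S$ as a closed subscheme of a vector bundle over $S_0$. Around these points of $U$, use frames extracted from our bases. The matrices of the inclusions and of the $\lambda$-connections in these frames converge. Hence $s_i\to s_\infty$.
\end{proof}

\subsection{Uniqueness of limits}

The argument is a variant of Langton's \cite{Lan75}.

\begin{proof}[Proof of Lemma \ref{lem:unique}]
Let $V,V'$ be two limits. Choose a grid $\Gamma$ admissible for both, such that any two distinct numbers which are weights of $V$ or $V'$ along $D_j$ are separated by a point of $\Gamma_j$. For the stable summands of $V$ and $V'$, morphisms of $\Gamma$-systems are then morphisms of filtered $\lambda$-flat bundles. A nonzero one is an isomorphism, as the summands are stable of degree zero.

Consider the abelian category of periodic $\Gamma$-indexed systems of coherent sheaves on $X$, with compatible $\lambda$-connections having poles of a fixed large order. By the preceding paragraph and \cite[1.2]{Rin76}, the iterated extensions of the stable summands form a full subcategory $\sC$ closed under kernels and cokernels, whose simple objects are these summands.

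Along a subsequence, we have $\Gamma$-systems over $S$ and $S'$ and points $s_i\to s$, $s'_i\to s'$ as in Definition~\ref{def:alg}. The locus in $S\times S'$ where the two systems are isomorphic is the image of a scheme of finite type, and $(s,s')$ lies in its closure. Restricting to a curve, we obtain systems $\sE,\sE'$ over $\C[[t]]$ with special fibres $V,V'$ and isomorphic generic fibres. Multiplying the isomorphism by a power of $t$, we may assume $t^k\sE\subset\sE'\subset\sE$ for some $k$.

The objects $\sE/t^k\sE$ and $\sE'/t^k\sE'$ lie in $\sC$. So does $Q=\sE/\sE'$, the cokernel of a morphism between them. We have an exact sequence
\[
0\to\ker(t|Q)\to V'\to V\to\coker(t|Q)\to0 .
\]
Its outer terms have the same class in $K_0(\sC)$. So $V$ and $V'$ have the same Jordan--H\"older factors. Being polystable, they are isomorphic.
\end{proof}

\subsection{A bound for the Hitchin map}\label{sec:curves}

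A nonzero symmetric differential remains nonzero on a general complete intersection curve. As $\BB$ has finite dimension, there are finitely many smooth curves $C\subset X$, meeting $D$ transversally at smooth points, such that restriction to their disjoint union is injective on $\BB$. Let $e$ be a common multiple of the ramification indices of the charts at the points of the sets $C\cap D$. For each $C$ choose a finite cover $Y\to C$ with ramification index $e$ at all points over $D$. Choose also a relatively compact disc $\Omega_Y$ in the preimage $Y^\circ$ of $U$.

\begin{lemma}\label{lem:curves}
Let $H_i\in\sH$. If for each $Y$ the pull-backs of the flat bundles $(E^1_i,h_i)$ satisfy the hypotheses of Theorem~\ref{thm:energy}, then $c(H_i)$ is bounded.
\end{lemma}

\begin{proof}
On $\Omega_Y$ we have $|c_k(H_i)|^{1/k}\le C|\theta_i|$, where both tensors are pulled back to $Y$. So $\sum_Y\int_{\Omega_Y}|c_k(H_i)|^{1/k}$ is bounded. As a function of $c_k$ in the $k$-th summand of $\BB$, this sum is continuous, homogeneous of degree $1/k$, and positive outside the origin. Hence it is proper.
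\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
It suffices to find a bounded subsequence in each subsequence. For $\lambda=0$ this is clear, since the characteristic polynomial is continuous in a family.

Let $\lambda=1$. Choose a grid admissible for the limit and invariant under $(\frac1e\Z)^J$, and a system over $S$ with points $s_i\to s$ as in Definition~\ref{def:alg}. Pulled back to $Y$, a lattice of the system is differentiably constant near $s$. So the flat bundles on $Y^\circ$ have a common underlying smooth bundle, on which the connections converge.

Let $x\in C\cap D_j$, with a coordinate $z$ on $C$ and a coordinate $u$ on $Y$ such that $z=u^e$. Near $x$ the lattices depend only on the $j$-th index. Fix $b\in\Gamma_j$. On $C\times S$, the successive quotients of the chain
\[
P_b\subset P_{b+1/e}\subset\dots\subset P_{b+1}=z^{-1}P_b
\]
are flat over $S$, hence locally free on $\{x\}\times S$. So near $(x,s)$ there are sections $v_1,\dots,v_r$ and integers $0\le n_k<e$ with the following property. For $0\le q<e$, a frame of $P_{b+q/e}$ is formed by the $v_k$ with $n_k\le q$ and the $zv_k$ with $n_k>q$. Then the $u^{n_k}v_k$ form a frame of the lattice $\sum_qu^qP_{b+q/e}$ on $Y\times S$.

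At $s_i$, this is the lattice of index $eb$ of the pull-back of the filtered bundle $P^1H_i$. Hypothesis (a) of Theorem~\ref{thm:energy} holds because the frame is defined in the family. Hypothesis (b) is Definition~\ref{def:goodfil}, with $\Phi$ the set of polar parts on $Y$ of the elements of $2\sI_x$. Hypothesis (c) follows from Theorem~\ref{thm:moc}~2), since the lattice has a frame with weights in $(eb-1,eb]$. Lemma~\ref{lem:curves} concludes the proof.
\end{proof}

\section{Remarks}

\subsection{Curves and nilpotent residues}\label{sec:earlier}

On a curve, the bijection is due to Simpson \cite{Sim90} in the tame case. In the irregular case, Sabbah \cite{Sab99} constructed harmonic metrics on flat bundles. For an unramified type with fixed weights and residues, Biquard and Boalch \cite{BB04} constructed a hyperk\"ahler manifold whose points are the stable objects on either side. For tame harmonic bundles on curves, continuity statements of various strengths appear in \cite{KW18}, \cite[Th.\,3.1]{Shu25} and \cite[App.\,A]{Su26}.

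In dimension $n\ge2$ with $D\neq\varnothing$, the results known to us concern nilpotent residues. There, \cite{BBT24} gives a continuous bijection and \cite{Tra26} the continuity of its inverse. In Theorem~\ref{thm:betti} this case is the locus of representations with unipotent monodromy at infinity. Mochizuki \cite{Moc26} proved that flat bundles with bounded rank and irregularity form a bounded family. We do not use that result.

\subsection{Moduli schemes}\label{sec:git}

Fix the weights and their multiplicities. A system for an admissible grid which separates the weights is then a family of parabolic bundles with $\lambda$-connection. Suppose that these objects have a moduli scheme $R/\!\!/G$ constructed by geometric invariant theory from a family over $R$, the polystable objects giving closed orbits.

Convergence in the sense of Definition~\ref{def:alg} implies convergence in $(R/\!\!/G)(\C)$, because classifying maps are morphisms. The converse follows from a theorem of Neeman \cite{Nee85}: for a reductive group acting on an affine variety, the Kempf--Ness set consists of points with closed orbit and maps properly onto the quotient. Hence a convergent sequence in the quotient lifts, along a subsequence, to a convergent sequence of points with closed orbit. So Theorem~\ref{thm:main} restricts to a homeomorphism for the Euclidean topologies of such moduli schemes, singular points included.

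\subsection{Scope}

The pair $(X,D)$ and the irregular type are fixed throughout. Theorem~\ref{thm:main} compares Higgs bundles with flat bundles. On the side of representations we treat only the tame case, and not the moduli of Stokes data.

\section{The character variety}\label{sec:betti}

Let $\sI$ be the tame type, and let $\sH^{\rm im}\subset\sH$ correspond to $\sM_0^{\rm im}$. It is closed, since the eigenvalues of the residues depend continuously on $c(H)$.

We use two facts from \cite[Part\,5]{Moc07}, see also \cite{JZ97} and, for curves, \cite{Sim90}. First, the monodromy is a bijection from $\sH^{\rm im}$ to the set of classes of semisimple representations of rank $r$ of $\pi_1(U)$. Second, for $H\in\sH^{\rm im}$, the flat sections of $H$ and of its dual are $O(|z|^{-\eps})$ for all $\eps>0$, on sectors of a disc transversal to $D$.

\begin{proof}[Proof of Theorem \ref{thm:betti}]
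By Theorem~\ref{thm:main} we may replace $\sM_0^{\rm im}$ with $\sH^{\rm im}$. The monodromy is then a continuous bijection onto the character variety. Let $H_i,H\in\sH^{\rm im}$ be such that the monodromy classes of $H_i$ converge to that of $H$. By Neeman's theorem, recalled in Section~\ref{sec:git}, each subsequence has a further subsequence along which the monodromy representations converge in suitable bases.

Pull them back to a curve $Y^\circ$ of Section~\ref{sec:curves}. At a puncture, choose a branch of the logarithm which is holomorphic near the spectrum of the limit of the local monodromies. It yields convergent frames in which the connections are $d+R_i\,du/u$, with constant convergent matrices $R_i$. So hypotheses (a) and (b) of Theorem~\ref{thm:energy} hold with $\Phi=\{0\}$. These frames differ from flat frames by $u^{R_i}$, so (c) holds by the growth property of flat sections.

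By Lemma~\ref{lem:curves}, $c(H_i)$ is bounded. By Proposition~\ref{prop:compact}, a subsequence converges to some $H'\in\sH^{\rm im}$. It has the same monodromy class as $H$, so $H'=H$. Hence $H_i\to H$.
\end{proof}

\appendix

\section{A uniform curvature estimate}\label{app:A}

The following is a version of Simpson's main estimate \cite{Sim90} and of its wild form in \cite[\S7.2]{Moc11}. The exponential decay in Lemma~\ref{lem:proj} is Mochizuki's asymptotic orthogonality, see also \cite{Moc16}. We need constants which remain bounded when eigenvalues of the residues collide, so we give a complete proof.

\begin{thm}\label{thm:curv}
Given $n,r,p$ and $A>0$, there is a constant $C$ with the following property. Let $(E,\dbar,\theta,h)$ be a harmonic bundle of rank $r$ on the unit ball of $\C^n$. Let $g_1,\dots,g_p$ be holomorphic one-forms such that
\begin{itemize}
\item[(a)] at each point, each eigenform of $\theta$ is within distance $A$ of some $g_k$;
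\item[(b)] each difference $G=g_k-g_l$ satisfies $|\nabla G|\le A|G|^{3/2}$.
\end{itemize}
Then $|R(h)|\le C$ at the origin.
\end{thm}

We write $\theta=\sum f_jd\zeta_j$, $\Delta=\sum\partial_j\dbar_j$, and $K=(\sum_{j,k}|[f_j,f_k^\dagger]|^2)^{1/2}$, with Hilbert--Schmidt norms. Up to a normalization, $K=|R(h)|$. If $s$ is a holomorphic endomorphism commuting with $\theta$, the Bochner formula and $R(h)=-[\theta,\theta^\dagger]$ give
\begin{equation}\label{eq:bochner}
\Delta|s|^2\ge\sum_j\bigl\langle[[f_j,f_j^\dagger],s],s\bigr\rangle=\sum_j|[f_j^\dagger,s]|^2 .
\end{equation}
If $f$ is an upper triangular matrix, the sum of the first $q$ diagonal entries of $[f,f^\dagger]$ is $\sum_{a\le q<b}|f_{ab}|^2$. So its strictly upper triangular part $f^+$ satisfies
\begin{equation}\label{eq:schur}
|f^+|^2\le C_r\,|[f,f^\dagger]| .
\end{equation}

\begin{lemma}\label{lem:proj}
Let $\pi$ be a holomorphic projector commuting with $\theta$ on a ball of radius $\varrho$. Assume that at each point the eigenforms on $\im\pi$ are at distance at least $\gamma>0$ from those on $\ker\pi$, and that $K\le M\gamma^2$. Then $|\pi|\le C$, and at the centre $|\pi-\pi^\dagger|\le C\exp(-c\gamma\varrho)$. Here $C,c>0$ depend only on $n,r,M$.
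\end{lemma}

\begin{proof}
At a point, choose an orthonormal basis which triangularizes all the $f_j$ and whose first vectors span $\im\pi$. Write
\[
f_j=\begin{pmatrix}a_j&b_j\\0&d_j\end{pmatrix},\qquad
\pi=\begin{pmatrix}1&\eta\\0&0\end{pmatrix}.
\]
Then $a_j\eta-\eta d_j=b_j$. By \eqref{eq:schur}, the off-diagonal entries of $f_j$ are $O(\gamma)$. For each entry $\eta_{kl}$ there is $j$ with $|(a_j)_{kk}-(d_j)_{ll}|\ge\gamma/\sqrt n$. Solving for the entries of $\eta$ successively, starting from the lower left corner, gives
\[
\gamma^2|\eta|^2\le C\sum_j|b_j|^2 .
\]
In particular $\eta$ is bounded. The lower left block of $[f_j^\dagger,\pi]$ is $b_j^\dagger$. So by \eqref{eq:bochner} the bounded function $\phi=|\pi|^2-\rk\pi=|\eta|^2=\frac12|\pi-\pi^\dagger|^2$ satisfies $\Delta\phi\ge c_1\gamma^2\phi$. Let $x_\mu$ be real coordinates on the ball. The maximum principle, comparing $\phi$ with a multiple of $\sum_\mu\cosh(\sqrt{c_1}\,\gamma x_\mu)$, gives the decay.
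\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curv}]
Assume that there is a sequence of examples with $K(0)\to\infty$. We omit its index, and $o(1)$ refers to it.

\subsubsection*{Rescaling}
Let $y$ maximize $(\frac12-|y|)^2K(y)$ over $|y|\le\frac12$. Set $t=K(y)^{1/2}$ and $R=\frac12(\frac12-|y|)t$. Both tend to infinity. Use $t(\zeta-y)$ as new coordinates. Then $K(0)=1$ and $K\le4$ on the ball $B(R)$. The distance in (a) becomes $A/t$. The constant in (b) becomes $\eps=At^{-1/2}\to0$. So each difference $G$ either vanishes identically, or is such that $|G|^{-1/2}$ is $\eps/2$-Lipschitz.

Decrease $R$ so that still $R\to\infty$, but $\eps R\to0$. Along a subsequence, each $|G(0)|$ has a limit in $[0,\infty]$. If this limit is $0$, then $G\to0$ uniformly on $B(R)$, and we discard one of the two forms. We may thus assume that on $B(R)$ the $g_k$ are at mutual distances at least some fixed $\delta>0$, and that each eigenform is within $o(1)$ of one of them. Let $\pi_k$ be the corresponding holomorphic spectral projectors. Write
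\[
\theta=\theta_1+\theta_0,\qquad\theta_1=\sum_kg_k\pi_k .
\]
The eigenforms of $\theta_0$ are $o(1)$.

\subsubsection*{The large part}
Fix $y\in B(R/2)$. Choose a spanning tree of minimal length for the finite metric space of the $g_k(y)$, rooted at $g_1$. For an edge $e$, let $G_e$ be the difference of the forms at its ends, the one nearer to the root being subtracted. Set $\gamma_e=|G_e(y)|\ge\delta$. Let $\pi_e$ be the sum of the $\pi_k$ over the vertices which $e$ separates from the root. Then
\[
\theta_1=g_1+\sum_eG_e\pi_e .
\]
By minimality, two forms on different sides of $e$ are at distance at least $\gamma_e$ at $y$. By the Lipschitz property, they are at distance at least $\frac49\gamma_e$ on the ball around $y$ of radius $\varrho_e=\min(R/2,\gamma_e^{-1/2}/\eps)$. So Lemma~\ref{lem:proj} applies to $\pi_e$ on that ball with $\gamma=\gamma_e/3$. Since
\[
\gamma_e\varrho_e\ge\gamma_e^{1/2}\min(\delta^{1/2}R/2,\,1/\eps),
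\]
we obtain, uniformly in $y$,
\begin{equation}\label{eq:decay}
|\pi_e|\le C,\qquad\gamma_e^2\,|\pi_e-\pi_e^\dagger|=o(1)\qquad\text{at }y .
\end{equation}

This has three consequences on $B(R/2)$. First,
\[
[\pi_e,\pi_{e'}^\dagger]=[\pi_e-\pi_e^\dagger,\pi_{e'}^\dagger]=[\pi_e,\pi_{e'}^\dagger-\pi_{e'}].
\]
Applying \eqref{eq:decay} to the longer of the two edges gives $[\theta_1,\theta_1^\dagger]=o(1)$.

Second, $\theta_0$ is bounded. Indeed, in an orthonormal basis which triangularizes $\theta$, its diagonal is $o(1)$. Its strictly upper triangular part is $\theta^+-\sum G_e\pi_e^+$, which is bounded by \eqref{eq:schur} and \eqref{eq:decay}.

Third, $\theta_0$ commutes with the $\pi_e$. So $[\theta_0,\pi_e^\dagger]=[\theta_0,\pi_e^\dagger-\pi_e]$, and $[\theta_0,\theta_1^\dagger]=o(1)$.

\subsubsection*{The small part}
Let $s$ be the coefficient of $d\zeta_j$ in $\theta_0$. By the third consequence, $[f_j^\dagger,s]=[s^\dagger,s]+o(1)$. By \eqref{eq:schur}, $|s|^2\le C|[s^\dagger,s]|+o(1)$. So \eqref{eq:bochner} gives
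\[
\Delta|s|^2\ge c|s|^4-o(1)\qquad\text{on }B(R/2).
\]
As $s$ is bounded, for a large fixed $C'$ the function $|s|^2-C'|\zeta|^2/R^2$ attains its maximum inside $B(R/2)$. At that point $\Delta|s|^2\le nC'/R^2$, so $|s|=o(1)$ there. Hence $|s(0)|=o(1)$.

All four terms of $[\theta_1+\theta_0,\theta_1^\dagger+\theta_0^\dagger]$ therefore tend to zero at the origin. This contradicts $K(0)=1$.
\end{proof}

\section{An energy estimate on curves}\label{app:B}

Let $Y$ be a compact Riemann surface and let $Y^\circ$ be the complement of finitely many punctures.

\begin{thm}\label{thm:energy}
Let $\nabla_i$ be flat connections on a smooth bundle of rank $r$ on $Y^\circ$, converging in $C^\infty_{\rm loc}$. Let $h_i$ be a harmonic metric for $\nabla_i$, with Higgs field $\theta_i$. Assume that around each puncture, on a fixed punctured disc with coordinate $u$, there are $\nabla_i$-holomorphic frames converging in $C^\infty_{\rm loc}$ to a frame, with the following properties.
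\begin{itemize}
\item[(a)] The connection matrices are $u^{-N}A_i(u)\,du$, where $N$ is fixed and the $A_i$ are holomorphic and converge on the disc.
\item[(b)] The formal lattice $P=\C[[u]]^r$ spanned by the frame is a direct sum $\bigoplus_{\fa\in\Phi}P_{i,\fa}$ such that $(\nabla_i-d\fa)P_{i,\fa}\subset P_{i,\fa}\,du/u$. Here $\Phi\subset u^{-1}\C[u^{-1}]$ is a fixed finite set.
\item[(c)] The eigenvalues of the Gram matrix of $h_i$ lie between $|u|^{C}$ and $|u|^{-C}$ in a neighbourhood of the puncture. The constant $C$ is fixed, and the neighbourhood may depend on $i$.
\end{itemize}
Then $\int_\Omega|\theta_i|_{h_i}$ is bounded for each relatively compact disc $\Omega\subset Y^\circ$.
\end{thm}

In a local flat frame, a metric $\kappa$ is a map to the symmetric space of positive Hermitian matrices. Let $T(\kappa)$ be its tension field. If $A=\sum A_\mu dx_\mu$ is the connection matrix in a $\kappa$-orthonormal frame and in conformal real coordinates, then up to sign
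\begin{equation}\label{eq:tension}
T(\kappa)=\sum_\mu\Bigl(\partial_\mu(A_\mu+A_\mu^\dagger)+[A_\mu,A_\mu^\dagger]\Bigr).
\end{equation}
Its $L^1$ norm is conformally invariant. We have $T(h_i)=0$, and $|dh_i|$ is a constant multiple of $|\theta_i|$.

We compare $h_i$ with a reference metric, as in the existence proofs of \cite{Sim90} and \cite{Sab99}. Our reference metric need not have the growth of $h_i$. This freedom allows a choice which is uniform when the residues degenerate.

\begin{lemma}\label{lem:reference}
For $i$ large there are metrics $\kappa_i$, relatively compact among metrics in $C^\infty_{\rm loc}(Y^\circ)$, such that $\|T(\kappa_i)\|_{L^1}$ is bounded and the eigenvalues of $\kappa_i^{-1}h_i$ satisfy a bound as in {\rm(c)}.
\end{lemma}

\begin{proof}
We work at a puncture. We first show that the projectors onto the $P_{i,\fa}$ converge coefficientwise. Write $\fa=\sum\fa_ku^{-k}$, and let $\fa_{>k}$ be the part of pole order greater than $k$. Let $\pi^k_{i,\fa}$ be the projector onto the sum of the $P_{i,\fb}$ with $\fb_{>k}=\fa_{>k}$. It is the identity for $k$ large. Assume that it converges for some $k\ge1$. Then so does the $\C$-linear operator
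\[
B_i=u^k\bigl(\nabla_{i,u\partial_u}-u\partial_u\fa_{>k}\bigr)\pi^k_{i,\fa}.
\]
For $\fb$ as above, $B_i+k\fb_k$ maps $u^qP_{i,\fb}$ into $u^{q+1}P_{i,\fb}$ for all $q$. So on $P/u^qP$, the projector $\pi^{k-1}_{i,\fa}$ is $\pi^k_{i,\fa}$ times a polynomial in $B_i$ which does not depend on $i$. Hence it converges too. We conclude by descending induction.

Take a basis of $\C^r$ adapted to the limits of the constant terms of these projectors, and apply the projectors to it. For $i$ large this gives convergent formal frames of the $P_{i,\fa}$. Change each of them by a constant unitary matrix, so that the residue of $\nabla_i-d\fa$ becomes upper triangular. Fix a large integer $p$, and truncate the frames at order $p+N+1$. We obtain holomorphic frames $e_1,\dots,e_r$ on a fixed smaller disc. They differ from the given frames by matrices which are uniformly bounded, together with their inverses. In these frames the connection matrix is
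\[
dQ+(M_i+u^pM'_i)\,du/u .
\]
Here $Q$ is the diagonal matrix of the $\fa$. The matrix $M_i$ is block diagonal and $M_i(0)$ is upper triangular. Both $M_i$ and $M_i'$ are holomorphic and uniformly bounded.

Define $\kappa_i$ near the puncture by declaring the $|u|^{k/r}e_k$ orthonormal, and use the coordinate $\log u$. Passing to this frame multiplies the entry $(k,l)$ by $|u|^{(l-k)/r}$, and adds a constant diagonal form. The entries of $M_i$ below the diagonal vanish at $0$. So the new connection matrix is
\[
dQ+A^0+A^1+A^2 .
\]
Here $A^0$ is constant, diagonal and bounded. The form $A^1$ is block diagonal and $O(|u|^{1/r})$, and $A^2=O(|u|^{p-1})$. The same bounds hold for their first derivatives.

The real part of $Q$ is harmonic, and $Q,Q^\dagger$ commute with all block diagonal matrices. For $p$ large, \eqref{eq:tension} thus gives $T(\kappa_i)=O(|u|^{1/r})$, uniformly in $i$. This is integrable on the half-cylinder. We glue these metrics to a fixed metric on $Y^\circ$ by a fixed cut-off function.
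\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
We drop the index $i$. All bounds below are uniform in it, and $\Delta=\sum\partial_\mu^2$.

\subsubsection*{A pointwise inequality}
At a given point, choose a flat frame in which $\kappa=1$ and $h$ is diagonal with decreasing entries. Write $\partial_\mu h=h^{1/2}\alpha_\mu h^{1/2}$ and $\partial_\mu\kappa=\beta_\mu$, so that $|dh|=|\alpha|$ and $|d\kappa|=|\beta|$. Set
\[
F=\tr(\kappa^{-1}h),\qquad\varphi=\log F,\qquad Z_\mu=\alpha_\mu h^{1/2}-h^{1/2}\beta_\mu .
\]
Along the geodesics $h^{1/2}\exp(t\alpha_\mu)h^{1/2}$ and $\exp(t\beta_\mu)$, the first derivative of $F$ at $t=0$ is $\tr(h^{1/2}Z_\mu)$ and the second is $|Z_\mu|^2$. Since $T(h)=0$, the chain rule gives $\Delta F\ge|Z|^2-F|T(\kappa)|$. Hence
\begin{equation}\label{eq:sub}
\Delta\varphi+|T(\kappa)|\ge q,\qquad\text{where } q=|Z|^2/F-|d\varphi|^2 .
\end{equation}
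By the Cauchy--Schwarz inequality, $q\ge0$.

Let $v_1,\dots,v_r$ be the flat frame. The first entry of $h$ is the largest, so it is at least $F/r$. Applying $Z_\mu$ to $v_1$ therefore gives
\begin{equation}\label{eq:column}
|\alpha_\mu v_1|\le|\beta|+\sqrt{r/F}\,|Z|\le|d\kappa|+\sqrt r\,\bigl(q^{1/2}+|d\varphi|\bigr).
\end{equation}

\subsubsection*{Integration}
Near a puncture set $x=-\log|u|$. By Lemma~\ref{lem:reference}, $|\varphi|\le C_1x$ for $x$ large. Let $\chi_R=\chi(x/R)$, where $\chi$ is a fixed cut-off function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Extend it by $1$ to $Y^\circ$. Since $\Delta\chi_R=O(R^{-2})$ on the cylinder, we have $\int|\varphi\,\Delta\chi_R|\le C_2$ for $R$ large. The threshold for $R$ depends on $i$, but $C_1$ and $C_2$ do not.

Multiply \eqref{eq:sub} by $\chi_R$, integrate by parts, and apply Fatou's lemma. This gives
\[
\int_{Y^\circ}q\le\int_{Y^\circ}\bigl(\Delta\varphi+|T(\kappa)|\bigr)\le C_2+\|T(\kappa)\|_{L^1}.
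\]
So $q$ and $\Delta\varphi$ are bounded in $L^1(Y^\circ)$. For a smooth function $\eta$ on $Y$,
\[
\int\varphi\chi_R\,\Delta\eta=\int\eta\chi_R\,\Delta\varphi-\int\eta\varphi\,\Delta\chi_R-2\int\varphi\,\langle d\eta,d\chi_R\rangle .
\]
The last term tends to zero as $R\to\infty$, because $d\eta$ decays exponentially on the cylinder. Hence the Laplacian of $\varphi$, as a distribution on $Y$, is a measure of bounded total variation. The gradient of the Green function of $Y$ is integrable, so $d\varphi$ is bounded in $L^1(Y)$. It follows that the right-hand side of \eqref{eq:column} is bounded in $L^1(\Omega)$.

\subsubsection*{Exterior powers}
Apply the same argument to the metrics induced on the $k$-th exterior power, for $1\le k\le r$. The induced map of symmetric spaces is totally geodesic and Lipschitz, so the required properties of $h$ and $\kappa$ are preserved. The largest entry of $\Lambda^kh$ belongs to $v_1\wedge\dots\wedge v_k$. Up to signs, the coordinates of the image of this vector under $\alpha_\mu$ are
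\[
\sum_{a\le k}(\alpha_\mu)_{aa}\qquad\text{and}\qquad(\alpha_\mu)_{ab}\quad(b\le k<a).
\]
As $k$ varies, they control all the entries of the Hermitian matrix $\alpha_\mu$. So $|dh|$ is at most a constant times the sum over $k$ of the right-hand sides of \eqref{eq:column}. It is therefore bounded in $L^1(\Omega)$.
\end{proof}

\begin{thebibliography}{BBT24}

\bibitem[BBT24]{BBT24} B.~Bakker, Y.~Brunebarbe, J.~Tsimerman, \emph{The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms}, arXiv:2408.16441.

\bibitem[BB04]{BB04} O.~Biquard, P.~Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. \textbf{140} (2004), 179--204.

\bibitem[Dem82]{Dem82} J.-P.~Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 457--511.

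\bibitem[DS14]{DS14} S.~Donaldson, S.~Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. \textbf{213} (2014), 63--106.

\bibitem[FFO26]{FFO26} O.~Fujino, T.~Fujisawa, T.~Ono, \emph{Notes on acceptable bundles II}, arXiv:2604.05233.

\bibitem[JZ97]{JZ97} J.~Jost, K.~Zuo, \emph{Harmonic maps of infinite energy and rigidity results for representations of fundamental groups of quasiprojective varieties}, J. Differential Geom. \textbf{47} (1997), 469--503.

\bibitem[Ked11]{Ked11} K.~Kedlaya, \emph{Good formal structures for flat meromorphic connections, II: excellent schemes}, J. Amer. Math. Soc. \textbf{24} (2011), 183--229.

\bibitem[KW18]{KW18} S.~Kim, G.~Wilkin, \emph{Analytic convergence of harmonic metrics for parabolic Higgs bundles}, J. Geom. Phys. \textbf{127} (2018), 55--67.

\bibitem[Lan75]{Lan75} S.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. (2) \textbf{101} (1975), 88--110.

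\bibitem[Moc07]{Moc07} T.~Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules}, Mem. Amer. Math. Soc. \textbf{185} (2007), nos.~869--870.

\bibitem[Moc11]{Moc11} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem[Moc16]{Moc16} T.~Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. \textbf{9} (2016), 1021--1073.

\bibitem[Moc21]{Moc21} T.~Mochizuki, \emph{Good wild harmonic bundles and good filtered Higgs bundles}, SIGMA \textbf{17} (2021), paper 068.

\bibitem[Moc26]{Moc26} T.~Mochizuki, \emph{Algebraic integrable connections with bounded irregularity}, arXiv:2603.02750.

\bibitem[Nee85]{Nee85} A.~Neeman, \emph{The topology of quotient varieties}, Ann. of Math. (2) \textbf{122} (1985), 419--459.

\bibitem[Rin76]{Rin76} C.~M.~Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra \textbf{41} (1976), 269--302.

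\bibitem[Sab99]{Sab99} C.~Sabbah, \emph{Harmonic metrics and connections with irregular singularities}, Ann. Inst. Fourier \textbf{49} (1999), 1265--1291.

\bibitem[Shu25]{Shu25} C.~Shu, \emph{The tame Deligne--Simpson problem}, arXiv:2509.11841.

\bibitem[Sim90]{Sim90} C.~Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990), 713--770.

\bibitem[Sim94]{Sim94} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES \textbf{80} (1994), 5--79.

\bibitem[Su26]{Su26} T.~Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.

\bibitem[Tra26]{Tra26} Q.-A.~Tran, \emph{On the nilpotent residue non-abelian Hodge correspondence for higher-dimensional quasiprojective varieties}, arXiv:2601.15553.

\end{thebibliography}

\end{document}
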